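\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{On the free boundary in the nonlocal superconductivity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free boundary in the nonlocal superconductivity problem, where an equation for the fractional Laplacian holds only at points with nonzero gradient. For analytic data and every $s\in(0,1)$, we prove that the free boundary is rectifiable, has locally finite $(n-1)$-dimensional measure, and is a real-analytic hypersurface on a dense open subset. No sign is assumed, and the solution may take different values on different vortex patches. The main tool is a frequency formula that does not see these values.
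\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the size and the smoothness of the free boundary in a nonlocal model of superconductivity, in which an elliptic equation is available only away from the critical points of the solution.

In the mean-field theory of superconductivity \cite{C95,ESS}, vortices are moved by the gradient of a potential that they generate. At equilibrium the potential is constant on each vortex patch and solves an elliptic equation elsewhere. The constants are unknown and vary from patch to patch. If the vortices interact through a Riesz kernel, the elliptic operator is a fractional Laplacian. Stationary states of the porous medium equation with fractional pressure \cite{CV} have the same structure.

The local model is $\Delta u=g$ in $\{Du\neq0\}$. Caffarelli and Salazar \cite{CS02} proved interior estimates for it and, for nondegenerate $g$, bounded the $(n-1)$-dimensional measure of the free boundary. Caffarelli, Salazar and Shahgholian \cite{CSS04} proved that the free boundary is regular where the patches are thick.

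The nonlocal model was formulated by Ara\'ujo and Sobral \cite{AS}, who obtained $C^{1,\alpha}$ estimates for $s>1/2$; see also \cite{STU}. These works do not study the free boundary. As far as we know, it was not even known to have zero Lebesgue measure.

We consider the problem in the form
\begin{equation}\label{prob}
\left\{
\begin{array}{rcl}
(-\Delta)^su=f&\text{in}&B_1\cap\Omega,\\
Du=D\varphi&\text{in}&B_1\setminus\Omega,
\end{array}\right.
\end{equation}
where $f$ and $\varphi$ are given; the basic case is $\varphi=0$. A \emph{solution} is a pair $(u,\Omega)$, where $\Omega\subset\R^n$ is open, $u\in C^1(B_1)$, and $\int_{\R^n}|u|(1+|x|)^{-n-2s}<\infty$. For $s>1/2$, viscosity solutions are $C^1$ by \cite{AS}. For $s\le1/2$ this is part of our definition. The \emph{vorticity}, the \emph{patches} and the \emph{free boundary} are
\[
\omega\coloneqq(-\Delta)^su-f\ \text{ in }\mathcal D'(B_1),\qquad P\coloneqq\supp\omega,\qquad \Gamma\coloneqq B_1\cap\partial P .
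\]
We call a solution \emph{trivial} if $\omega=0$ and $u-\varphi$ is constant in $B_1$.

\subsection{Difficulties in the nonlocal setting}
In the local model, a nondegenerate right-hand side forces quadratic growth away from the free boundary, and the measure estimate rests on this. Problem \eqref{prob} has no such lower bound. For every integer $m\ge1$, the function $(\frac14-|x|^2)_+^{m+s}$ solves it with $\varphi=0$ and a polynomial $f$, see \cite{Dy}. Thus solutions can vanish to arbitrarily high order along the whole free boundary, and vanishing to infinite order has to be excluded.

For the fractional obstacle problem, which is a special case of \eqref{prob}, this is done with Almgren's frequency formula \cite{ACS,CSS08}. That formula is also the basis of the measure estimates of Focardi and Spadaro \cite{FS18,FS22}. Let $U$ be the extension of $u$ to the upper half-space, and take $f=\varphi=0$. Almgren's argument needs the last term to vanish in
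\[
\int_{B_r^+(p)}y^{1-2s}|\nabla U|^2=\int_{S_r^+(p)}y^{1-2s}(U-u(p))\,\partial_\nu U+c_s\int_{B_r(p)}(u-u(p))\,\omega .
\]
This is the case when all patches lie at the level $u(p)$. In \eqref{prob} they do not, infinitely many levels might accumulate at $p$, and the term has no sign. There is also no minimality or comparison principle to take its place.

\subsection{Main results and their consequences}
We replace Almgren's quotient by
\begin{equation}\label{introN}
N(p,r)=\frac{r\int_{S_r^+(p)}y^{1-2s}(\partial_\nu U)^2}{\int_{B_r^+(p)}y^{1-2s}|\nabla U|^2},
\end{equation}
which involves only $\nabla U$, and prove that it is nondecreasing in $r$. Our first theorem is the nonlocal counterpart of the measure estimate in \cite{CS02}.

\begin{theorem}\label{thm1}
Let $s\in(0,1)$, let $f$ and $\varphi$ be real-analytic in $B_1$, and let $(u,\Omega)$ be a nontrivial solution of \eqref{prob}. Then $\omega$ is continuous, and the set
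\[
\Sigma\coloneqq\{x\in B_1: Du(x)=D\varphi(x),\ \omega(x)=0\},
\]
which contains $\Gamma$ and $B_1\cap\partial\Omega$, is countably $(n-1)$-rectifiable. For each compact $K\subset B_1$ there is $C$ such that
\[
\big|\{x:\dist(x,\Sigma\cap K)<\rho\}\big|\le C\rho\qquad\text{for }0<\rho<1 .
\]
In particular $\cH^{n-1}(\Sigma\cap K)<\infty$, and $P$ and $\Omega$ have locally finite perimeter in $B_1$.
\end{theorem}

The constant depends only on $n$, $s$, a radius $r$ and an upper bound for $N(\cdot,r)$ on $K$. When $n=1$, the theorem says that the patches are locally finite in number. Smoothness of the data would not be enough: $u=\varphi=0$ solves \eqref{prob} for any smooth $f$, with $P=\supp f$.

The second theorem describes the free boundary. We write $\N=\{1,2,\dots\}$.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, every $p\in B_1$ has a finite order $\kappa(p)$, in the sense that
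\begin{equation}\label{order}
\sup_{B_r(p)}\big(r|D(u-\varphi)|+r^{2s}|\omega|\big)=r^{\kappa(p)+o(1)}\qquad\text{as }r\to0 .
\end{equation}
The function $\kappa$ is upper semicontinuous, and the following hold.
\begin{enumerate}
\item[(i)] $\Sigma=\{\kappa\ge1+s\}$. On $\Sigma$, the order has the form $m$, $m+s$ or $m+2s$ with $m\in\N$, except on a countably $(n-2)$-rectifiable set (countable if $n=2$, empty if $n=1$).
\item[(ii)] Let $\Gamma_{\rm reg}$ be the set of continuity points of $\kappa|_\Gamma$. It is open and dense in $\Gamma$, and contains every point of order $1+s$. Near each point of $\Gamma_{\rm reg}$, the free boundary is a real-analytic hypersurface with $P$ on exactly one side, and $\kappa|_\Gamma\equiv m+s$ for some $m\in\N$.
\end{enumerate}
\end{theorem}

In the obstacle problem it is customary to call regular only the points of order $1+s$. The example above shows that there may be none, so (ii) has to deal with all the orders $m+s$. We do not prove that $\Gamma\setminus\Gamma_{\rm reg}$ is $\cH^{n-1}$-negligible.

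Both theorems apply to the no-sign obstacle problem, in which $u=|Du|=0$ outside $\Omega$. They also apply to equilibria of vortices of one sign in a confining potential $-\varphi$. For these we obtain a complete alternative, as in \cite{CSS04}.

\begin{theorem}\label{thm3}
Let $n\ge2$ and $s\in(0,1)$. Let $u$ be the Riesz potential of a compactly supported finite measure $\omega\ge0$, so that $(-\Delta)^su=\omega$. Assume that $u\in C^1(B_1)$ and $Du=D\varphi$ on $B_1\cap\supp\omega$, where $\varphi$ is real-analytic and $\Delta\varphi<0$ in $B_1$. Then at each $p\in\Gamma$ one of the following holds.
\begin{enumerate}
\item[(i)] $\kappa(p)=1+s$, and $\Gamma$ is a real-analytic hypersurface near $p$.
\item[(ii)] $\kappa(p)=2$, the patches have zero density at $p$, and $u-\varphi$ has a second order Taylor expansion at $p$ with nonzero quadratic part.
\end{enumerate}
In particular, the whole reduced boundary of $P$ in $B_1$ is real-analytic.
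\end{theorem}

For the obstacle problem, Theorem \ref{thm1} and a version of Theorem \ref{thm2}(i) are due to Focardi and Spadaro \cite{FS18,FS22}; see also \cite{KW}. In that case Theorem \ref{thm3} is due to Barrios, Figalli and Ros-Oton \cite{BFR}, together with \cite{CSS08,KRS}. When $s=1/2$, the form $\pm dU$ is a $\mathbb Z/2$ harmonic $1$-form. For such forms Taubes \cite{Ta} developed a frequency theory, including the study of its continuity points, and Zhang \cite{Zh} proved rectifiability of the zero set in dimension four. This analogy suggested looking for a frequency of the gradient. Krummel \cite{Kr} proved analyticity of branch sets of constant frequency for two-valued harmonic functions. To our knowledge, Theorem \ref{thm2}(ii) is new even for the obstacle problem when $s\ne1/2$.

The proofs go as follows. The radial derivative $Z=(X-p)\cdot\nabla U$ vanishes on every patch, whatever its level. Using $Z$ twice as a test function gives the monotonicity of \eqref{introN}. The derivative of $N$ is the squared length of the part of $\nabla Z$ orthogonal to $\nabla U$. Since $Z$ is affine in $p$, this controls the flatness of $\Sigma$ at every scale, and the covering method of Naber and Valtorta \cite{NV}, used for frequency functions in \cite{DMSV,FS18}, then gives Theorem \ref{thm1}. For Theorem \ref{thm2}, we show that near a continuity point of order $m+s$, some derivative of $U$ of order $m-1$ solves the same free boundary problem and has order $1+s$.

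Section \ref{s:prelim} sets up the extended problem and states the results we quote. Section \ref{s:freq} proves the frequency formula, and Section \ref{s:blow} studies blow-ups. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s:measure} and \ref{s:reg}. Section \ref{s:sign} treats vortices of one sign.

\section{Preliminaries}\label{s:prelim}

Here we move the problem to the upper half-space, derive the basic identities there, and list the known results that we need.

Let $a=1-2s$ and $L_aU=\dv(y^a\nabla U)$. We write $X=(x,y)$, identify $p\in\R^n$ with $(p,0)$, and use $D$ for the gradient in $x$ and $\nabla$ for the full gradient. The ball in $\R^n$ is $B_r(p)$, the upper half-ball is $B_r^+(p)$, and $S^+_r(p)$ is the curved part of its boundary. We set
\[
\langle F,G\rangle_{p,r}=\int_{B_r^+(p)}y^aF\cdot G,\qquad \|F\|_{p,r}^2=\langle F,F\rangle_{p,r},\qquad E(p,r)=r^{2s-n}\|\nabla U\|_{p,r}^2 .
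\]
A \emph{domain} is a connected, relatively open subset of $\{y\ge0\}$. The words ``local'' and ``compact'' refer to this topology. Half-balls are always assumed to have their closure in the domain.

We use freely the Poincar\'e and Rellich inequalities in the weighted spaces $H^1_{\pm a}$, and the local boundedness of subsolutions \cite{FKS}. Traces of functions in $H^1_a$ and $H^1_{-a}$ belong locally to $H^s$ and $H^{1-s}$, respectively. A solution $U\in H^1_a$ of $L_aU=0$ is a \emph{Neumann solution} near a point of $\R^n$ if $y^a\partial_yU$ vanishes on $\{y=0\}$ near that point. It is a \emph{Dirichlet solution} if its trace is constant there. A Neumann solution is a smooth function of $(x,y^2)$, and a Dirichlet solution is a constant plus $y^{2s}$ times such a function. Both satisfy scale-invariant interior estimates. Homogeneous Neumann solutions are polynomials determined by their traces, and they span $L^2(S_1^+,y^a)$. See \cite{CSS08,KRS,STV}.

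Given a solution of $L_aU=0$, define
\[
V=DU,\qquad W=y^a\partial_yU,\qquad Z_p=(X-p)\cdot\nabla U=(x-p)\cdot V+y^{2s}W .
\]
Then $L_aV=L_aZ_p=0$, $L_{-a}W=0$, and
\begin{equation}\label{CR}
DW=y^a\partial_yV,\qquad \partial_yW=-y^a\dv_xV .
\end{equation}
Suppose that $\nabla U$ and $\nabla V$ are locally in $L^2(y^a)$. By \eqref{CR}, we then have $V,Z_p\in H^1_a$ and $W\in H^1_{-a}$ locally. We denote the traces of $V$ and $W$ by $v$ and $w$. The trace of $Z_p$ is $(x-p)\cdot v$. We say that $U$ belongs to the \emph{class $\cS$} if, in addition,
\[
v\,w=0\quad\text{a.e.}
\]
This class is invariant under dilations, rigid motions in $x$, and $U\mapsto cU+c'$. Since $U$ is analytic in $\{y>0\}$, a nonconstant $U\in\cS$ has $E(p,r)>0$ for all $p$ and $r$.

\begin{lemma}\label{criterion}
Let $L_aU=0$ in the interior of a domain. Assume that $V$ is continuous up to $\{y=0\}$, and that $U$ is a Neumann solution near each point where $v\ne0$. Then $U\in\cS$. Moreover, local bounds for $V$, together with bounds for $\nabla U$ on compact subsets of $\{y>0\}$, give local bounds for $\int y^a|\nabla U|^2$.
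\end{lemma}

\begin{proof}
The even extension of $V_i$ solves the equation near the support of $(\pm V_i-\epsilon)_+$. Test with $\eta^2(\pm V_i-\epsilon)_+$, where $\eta$ is a cut-off, and let $\epsilon\to0$. This gives $\int y^a\eta^2|\nabla V|^2\le4\int y^a|V|^2|\nabla\eta|^2$. By \eqref{CR}, $\nabla W$ is locally bounded in $L^2(y^{-a})$. Integrating $\partial_yW$ from a fixed positive height, we see that the same holds for $W$. Finally, $w=0$ on $\{v\ne0\}$.
\end{proof}

\begin{lemma}\label{extension}
Under the assumptions of Theorem \ref{thm1}, there is a nonconstant $U\in\cS$, in a domain containing $B_1$, with $v=D(u-\varphi)$ and $w=-c_s\omega$ in $B_1$. Here $c_s>0$.
\end{lemma}

\begin{proof}
The Poisson extension $\bar u$ of \cite{CS07} satisfies $L_a\bar u=0$, and $y^a\partial_y\bar u\to-c_s(-\Delta)^su$ in distributions. Splitting $u$ with a cut-off shows that $D\bar u$ is continuous up to $B_1$. Set
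\[
\Phi=\sum_{k\ge0}A_ky^{2k}\Delta^k\varphi,\qquad F=\sum_{k\ge0}A'_ky^{2k+2s}\Delta^kf,
\]
where $A_0=1$, $A_0'=\frac1{2s}$, $A_k=-\frac{A_{k-1}}{2k(2k-2s)}$ and $A'_k=-\frac{A'_{k-1}}{2k(2k+2s)}$. By analyticity, the series converge near $B_1$, and they solve $L_a\Phi=L_aF=0$. Their traces are $\varphi$ and $0$, and their weighted normal derivatives are $0$ and $f$. Take $U=\bar u-\Phi+c_sF$. In $B_1\cap\Omega\supset\{v\ne0\}$, the function $u$ is smooth and $U$ is a Neumann solution. So Lemma \ref{criterion} applies.
\end{proof}

The next lemma justifies every integration by parts across the free boundary, about which nothing is known at this stage.

\begin{lemma}\label{orth}
Let $U\in\cS$. If $\zeta\in H^1_a$ has compact support and its trace vanishes a.e.\ on $\{w\ne0\}$, then
\[
\int y^a\nabla Y\cdot\nabla\zeta=0\qquad\text{for }Y=U,\quad Y=\xi\cdot V,\quad Y=Z_p .
\]
If $\zeta\in H^1_{-a}$ has compact support and its trace vanishes a.e.\ on $\{v\ne0\}$, then $\int y^{-a}\nabla W\cdot\nabla\zeta=0$.
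\end{lemma}

\begin{proof}
We first claim that if $g\in H^s(\R^n)$, $h\in H^{1-s}(\R^n)$ and $gh=0$ a.e., then $\langle\partial_ih,g\rangle=0$. Taking positive and negative parts, we may assume $g,h\ge0$. The function $t\mapsto\int g(x)h(x+te_i)\,dx$ is $C^1$, because $|\xi||\hat g||\hat h|\in L^1$. It is nonnegative and vanishes at $t=0$. So its derivative vanishes there, which is the claim.

For smooth $\zeta$ we have $\int y^a\nabla U\cdot\nabla\zeta=-\int w\zeta$. Differentiating this identity along translations and dilations, and using \eqref{CR} for the last formula, we get
\begin{gather*}
\int y^a\nabla V_i\cdot\nabla\zeta=-\langle\partial_iw,\zeta\rangle,\qquad
\int y^a\nabla Z_p\cdot\nabla\zeta=-\langle(x-p)\cdot Dw+2sw,\zeta\rangle,\\
\int y^{-a}\nabla W\cdot\nabla\zeta=\langle\dv v,\zeta\rangle .
\end{gather*}
These identities extend by density to the stated spaces. After multiplying $v$ and $w$ by a cut-off, the claim shows that the right-hand sides vanish.
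\end{proof}

\begin{lemma}\label{compact}
Let $U\in\cS$. The even extensions of $(\xi\cdot V)^\pm$ and $W^\pm$ are subsolutions for $L_a$ and $L_{-a}$, respectively. The functions $V$ and $W$ satisfy Caccioppoli's inequality, and
\begin{equation}\label{sup}
\sup_{B_r^+(p)}\big(r|V|+r^{2s}|W|\big)\le CE(p,2r)^{1/2}.
\end{equation}
Every sequence $U_j\in\cS$ with $\nabla U_j$ locally bounded in $L^2(y^a)$ has a subsequence converging to some $U\in\cS$ in the following sense: $\nabla U_j$, $\nabla V_j$ and $\nabla Z_{p,j}$ converge locally in $L^2(y^a)$, and $v_j$, $w_j$ converge locally in $L^2$.
\end{lemma}

\begin{proof}
Let $Y=\pm\xi\cdot V$. In Lemma \ref{orth} we may take $\zeta=\eta\min\{Y^+/\epsilon,1\}$ with $\eta\ge0$. Letting $\epsilon\to0$ shows that $Y^+$ is a subsolution. Taking $\zeta=\eta^2Y$ gives
\begin{equation}\label{cacc}
\int y^a\eta^2|\nabla Y|^2=-2\int y^a\eta Y\,\nabla Y\cdot\nabla\eta .
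\end{equation}
The same arguments apply to $W$. This proves the first assertions.

Consequently $V_j$ and $W_j$ are locally bounded in $H^1_a$ and $H^1_{-a}$. Along a subsequence they converge strongly in the weighted $L^2$ spaces, and their traces converge in $L^2$. Hence the limit is in $\cS$. The right-hand side of \eqref{cacc} passes to the limit, so $\nabla V_j$ converges strongly. By \eqref{CR}, so do $\nabla W_j$ and $\nabla Z_{p,j}$.
\end{proof}

From now on, convergence in $\cS$ has this meaning. We close with three quoted results. For a measure $\nu$ on $\R^n$ and $1\le k\le n-1$, let
\[
\beta_\nu(p,t)^2=\inf_L\,t^{-k-2}\int_{B_t(p)}\dist(q,L)^2\,d\nu(q),
\]
where $L$ ranges over affine $k$-planes.

\begin{proposition}[Naber--Valtorta {\cite[Theorem 3.4]{NV}}]\label{NV}
There are $\delta_0,C_R>0$, depending only on $n$, with the following property. Let $B_{t_i}(q_i)\subset B_2$ be disjoint balls with centers in $B_1$, and let $\nu=\sum t_i^k\delta_{q_i}$. If
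\[
\int_{B_r(x)}\int_0^r\beta_\nu(p,t)^2\,\frac{dt}t\,d\nu(p)\le\delta_0r^k\qquad\text{whenever }B_r(x)\subset B_2,
\]
then $\sum t_i^k\le C_R$.
\end{proposition}

\begin{proposition}[Azzam--Tolsa \cite{AT}]\label{AT}
Let $S$ be a Borel set with $\cH^k(S)<\infty$, and let $\nu=\cH^k|_S$. If $\int_0^1\beta_\nu(p,t)^2\frac{dt}t<\infty$ for $\nu$-a.e.\ $p$, then $S$ is countably $k$-rectifiable.
\end{proposition}

\begin{proposition}[Caffarelli--Salsa--Silvestre \cite{CSS08}, Koch--R\"uland--Shi \cite{KRS}]\label{KRS}
Let $U\in H^1_a(B_1^+)$ solve $L_aU=0$, and assume that $U\ge0$, $w\le0$ and $Uw=0$ on $B_1$. Suppose that $0$ is a boundary point of $\{U(\cdot,0)>0\}$ at which Almgren's frequency is $1+s$. Then, near $0$, this set is the region on one side of a real-analytic hypersurface.
\end{proposition}

\section{A frequency formula for the gradient}\label{s:freq}

This section contains the monotonicity formula. Let $U\in\cS$ be nonconstant, and define
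\[
N(p,r)=\frac{\langle\nabla U,\nabla Z_p\rangle_{p,r}}{\|\nabla U\|^2_{p,r}} .
\]
This quantity is continuous in $(p,r)$ and under convergence in $\cS$ to a nonconstant limit.

\begin{proposition}\label{mono}
The function $N$ coincides with \eqref{introN}, and
\begin{equation}\label{monoeq}
r\,\partial_rE=2NE,\qquad r\,\partial_rN=2\,\frac{\|\nabla Z_p-N\nabla U\|_{p,r}^2}{\|\nabla U\|_{p,r}^2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $U_r(X)=U(p+rX)$ and $Z_r(X)=Z_p(p+rX)$. Then $r\partial_rU_r=Z_r$ and $E=\|\nabla U_r\|_{0,1}^2$. The map $r\mapsto\nabla Z_r$ is continuous into $L^2(B_1^+,y^a)$. Hence
\[
r\,\partial_rE=2J,\qquad\text{where }J\coloneqq\langle\nabla U_r,\nabla Z_r\rangle_{0,1}=NE .
\]
The trace of $Z_p$ vanishes a.e.\ on $\{w\ne0\}$. So in Lemma \ref{orth} we may take $\zeta=\eta Z_p$, where $\eta$ is a radial cut-off converging to the indicator of $B_r^+(p)$. With $Y=U$ and $Y=Z_p$, we obtain, for a.e.\ $r$,
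\[
J=\int_{S_1^+}y^aZ_r\,\partial_\nu U_r=\int_{S_1^+}y^aZ_r^2,\qquad
\|\nabla Z_r\|_{0,1}^2=\int_{S_1^+}y^aZ_r\,\partial_\nu Z_r .
\]
Since $Z_p\in H^1_a$, the function $r\mapsto\int_{S_1^+}y^aZ_r^2$ is absolutely continuous. Thus the first identity holds for all $r$, which gives \eqref{introN}. The second one gives $r\,\partial_rJ=2\|\nabla Z_r\|^2_{0,1}$. Therefore
\[
r\,\partial_rN=\frac{2E\|\nabla Z_r\|_{0,1}^2-2J^2}{E^2}=\frac2E\,\|\nabla Z_r-N\nabla U_r\|_{0,1}^2 .\qedhere
\]
\end{proof}

In particular, the \emph{frequency} $\kappa(p)\coloneqq\lim_{r\to0}N(p,r)$ exists, is finite and is upper semicontinuous. Moreover,
\begin{equation}\label{doubling}
(R/r)^{2\kappa(p)}\le\frac{E(p,R)}{E(p,r)}\le(R/r)^{2N(p,R)}\qquad\text{for }r<R .
\end{equation}
By \eqref{doubling} and Lemma \ref{compact}, the rescalings
\[
U_{p,r}(X)=E(p,r)^{-1/2}\,U(p+rX)
\]
converge in $\cS$, along subsequences $r\to0$ and up to additive constants. We call the limits \emph{blow-ups} at $p$.

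A blow-up is nonconstant and satisfies $N(0,\cdot)\equiv\kappa(p)$. By \eqref{monoeq}, its functions $V$ and $W$ are homogeneous of degrees $\kappa(p)-1$ and $\kappa(p)-2s$. They are locally bounded and do not both vanish, so $\kappa(p)\ge\min\{1,2s\}$. After adding a constant, the blow-up is therefore homogeneous of degree $\kappa(p)$.

A blow-up cannot have $v=w=0$ in $B_1$, since it would then be a homogeneous Neumann solution with constant trace. It follows that
\begin{equation}\label{lower}
\sup_{B_r(p)}\big(r|v|+r^{2s}|w|\big)\ge c\,E(p,r)^{1/2}\qquad\text{for small }r,
\end{equation}
for some $c>0$ depending on $U$ and $p$. Since $E(p,r)=r^{2\kappa(p)+o(1)}$, estimates \eqref{sup} and \eqref{lower} identify the frequency with the order in \eqref{order}.

\section{Blow-up analysis}\label{s:blow}

We now classify the simplest blow-ups and show that points of low frequency lie away from the free boundary. A function is \emph{planar} if, after a rotation of $\R^n$, it depends only on $(x_1,y)$. With $\varrho=(x_1^2+y^2)^{1/2}$, let
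\[
h_1=(\varrho+x_1)^s(x_1-s\varrho),\qquad\text{so that}\qquad\partial_1h_1=(1-s^2)(\varrho+x_1)^s .
\]

\begin{lemma}\label{classify}
Let $U\in\cS$ be nonconstant and homogeneous of degree $\kappa$.
\begin{enumerate}
\item[(i)] If $U$ is planar, then one of the following holds:
\begin{itemize}
\item[(N)] $w\equiv0$, $v\ne0$ a.e., and $\kappa\in\N$;
\item[(D)] $v\equiv0$, $w\ne0$ a.e., and $\kappa-2s\in\N\cup\{0\}$;
\item[(M)] $v\neq0$ on one side of $\{x_1=0\}$, $w\ne0$ on the other, and $\kappa-s\in\N$.
\end{itemize}
\item[(ii)] If $\kappa<2$, then $U$ is planar. Up to an orthogonal change of $x$ and a factor, it is one of $x_1$, $y^{2s}$, $h_1$ and $x_1y^{2s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By homogeneity, $v$ or $w$ vanishes identically on each half-line. Where $v=0$, the trace of $U$ is zero, because $\kappa>0$. Write $U=\varrho^\kappa g(t)$ with $t=x_1/\varrho$. Then
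\[
(1-t^2)g''-(1+a)tg'+\kappa(\kappa+a)g=0,
\]
with a Neumann or a Dirichlet condition at each of $t=\pm1$. These conditions select the Frobenius exponents $0$ and $s$, respectively, so both cannot hold at the same endpoint. For exponents $\sigma_\pm\in\{0,s\}$, the eigenfunctions are $(1-t)^{\sigma_+}(1+t)^{\sigma_-}$ times the Jacobi polynomials. They form a complete system, and the one of degree $j$ corresponds to $\kappa=j+\sigma_++\sigma_-$. Since $\kappa\ge\min\{1,2s\}$, the list follows.

(ii) Expanding in homogeneous Neumann solutions gives
\begin{equation}\label{steklov}
\|\nabla Y\|_{0,1}^2\ge\int_{S_1^+}y^aY^2\qquad\text{if }Y\in H^1_a(B_1^+)\text{ and }\int_{S_1^+}y^aY=0 .
\end{equation}
Let $Y=\xi\cdot V$. Testing with $\eta Y^\pm$ in Lemma \ref{orth} and using homogeneity, we get $\|\nabla Y^\pm\|_{0,1}^2=(\kappa-1)\int_{S_1^+}y^a(Y^\pm)^2$. If $Y$ changed sign, a combination of $Y^+$ and $Y^-$ with zero mean would violate \eqref{steklov}. So $\xi\cdot V$ has a sign for every $\xi$. This forces $V$ to take its values in a line, and $U$ is planar. The eigenvalues in (i) are simple, and those below $2$ give the four functions listed.
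\end{proof}

Let $\mathcal P_1=\{\xi\cdot x:\xi\ne0\}$ and $\mathcal P_2=\{by^{2s}:b\ne0\}$.

\begin{lemma}\label{epsreg}
There is $\epsilon_0=\epsilon_0(n,s)>0$ with the following property. Suppose that $U\in\cS$ and $\|\nabla(U-\ell)\|_{0,2}\le\epsilon_0\|\nabla\ell\|_{0,2}$ for some $\ell\in\mathcal P_i$. Then $w=0$ a.e.\ in $B_1$ if $i=1$, and $v=0$ a.e.\ in $B_1$ if $i=2$.
\end{lemma}

\begin{proof}
Let $e(p,r)=\inf_{\ell\in\mathcal P_i}\|\nabla(U-\ell)\|_{p,r}/\|\nabla\ell\|_{p,r}$. We claim that there are $\theta,\epsilon_1>0$ such that $e(p,r)<\epsilon\le\epsilon_1$ implies $e(p,\theta r)<\epsilon/2$.

By scaling, let $p=0$ and $r=1$. Consider sequences with $\|\nabla\ell_j\|_{0,1}=1$ and $\|\nabla(U_j-\ell_j)\|_{0,1}<\epsilon_j\to0$, and set $\tilde U_j=(U_j-\ell_j)/\epsilon_j$. If $i=2$, then $\tilde V_j=V_j/\epsilon_j$, and Caccioppoli's inequality bounds $\nabla\tilde V_j$ locally. If $i=1$, then $\tilde W_j=W_j/\epsilon_j$, and Caccioppoli's inequality bounds $\nabla\tilde W_j$. By \eqref{CR}, this bounds $\partial_y\tilde V_j$ and $\Delta_x\tilde U_j$. The interior $H^2$ estimate on each slice $\{y=\text{const}\}$ then bounds $D\tilde V_j$.

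In both cases, $\tilde V_j$ and $\tilde W_j$ are locally bounded in $H^1_a$ and $H^1_{-a}$. Along a subsequence, $\nabla\tilde U_j\to\nabla\tilde U$ locally in $L^2(y^a)$, and the traces converge locally in $L^2$. If $i=1$, then $|\tilde v_j|\ge c/\epsilon_j$ a.e.\ on $\{\tilde w_j\ne0\}$. So the measure of this set tends to zero locally, and $\tilde w=0$. Likewise $\tilde v=0$ if $i=2$.

Thus $\tilde U$ is a Neumann or a Dirichlet solution. The leading term $\tilde\ell\in\mathcal P_i\cup\{0\}$ of its expansion at the origin satisfies
\[
\|\nabla(\tilde U-\tilde\ell)\|_{0,\theta}\le C\theta\,\|\nabla\ell_j\|_{0,\theta},\qquad C=C(n,s).
\]
Fix $\theta$ with $C\theta\le1/4$. The competitor $\ell_j+\epsilon_j\tilde\ell$ gives $e(0,\theta)<\epsilon_j/2$ for large $j$. This proves the claim.

If $\epsilon_0$ is small, iteration gives $e(p,\theta^j)\to0$ for every $p\in B_1$. By Lemma \ref{compact}, the corresponding rescalings subconverge to an element of $\mathcal P_i$. For $i=1$, the convergence of traces shows that $\{v=0\}$ has zero lower density at every point of $B_1$. Hence this set is negligible in $B_1$, and $w=0$ a.e.\ there. The case $i=2$ is the same, with $v$ and $w$ exchanged.
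\end{proof}

\begin{proposition}\label{Sigma}
Let $U\in\cS$ be nonconstant. Then $V$ and $W$ are continuous up to $\{y=0\}$, and
\[
\Sigma\coloneqq\{v=0,\ w=0\}=\{\kappa\ge1+s\}.
\]
If $U_j\to U$ in $\cS$, then for large $j$ we have $w_j=0$ on any given compact subset of $\{v\ne0\}$, and $v_j=0$ on any given compact subset of $\{w\ne0\}$.
\end{proposition}

\begin{proof}
If $\kappa(p)<1+s$, the blow-ups at $p$ belong to $\mathcal P_1\cup\mathcal P_2$, by Lemma \ref{classify}. By Lemma \ref{epsreg}, $U$ is then a Neumann or a Dirichlet solution near $p$. Its expansion shows that $v(p)\ne0$ or $w(p)\ne0$, respectively.

If $\kappa(p)\ge1+s$, then \eqref{sup} and \eqref{doubling} give $|V(X)|\le C|X-p|^s$ and $|W(X)|\le C|X-p|^{1-s}$. This proves the first assertions. The last one follows from Lemma \ref{epsreg}, applied in small balls around the points of the compact set.
\end{proof}

For any nonconstant $U\in\cS$ we write $P=\supp w$ and $\Gamma=\partial P$. By continuity, $v=0$ on $P$, and $\Gamma\subset\Sigma$.

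\section{Measure estimates}\label{s:measure}

In this section we prove Theorem \ref{thm1}. We work with strata of any dimension $k$, because the case $k=n-2$ is needed later.

Let $\Pi_{p,r}$ be the projection in $L^2(B_r^+(p),y^a)$ onto the orthogonal complement of $\nabla U$. Then \eqref{monoeq} reads
\begin{equation}\label{proj}
r\,\partial_rN(p,r)=2\,\|\Pi_{p,r}\nabla Z_p\|_{p,r}^2\big/\|\nabla U\|_{p,r}^2 .
\end{equation}
Let $\lambda_1(p,r)\le\dots\le\lambda_n(p,r)$ be the eigenvalues of the quadratic form
\[
Q_{p,r}(\xi)=r^2\,\|\Pi_{p,r}\nabla(\xi\cdot V)\|_{p,r}^2\big/\|\nabla U\|_{p,r}^2,\qquad\xi\in\R^n .
\]
They are scale invariant, and continuous in $(p,r)$ and in $U$.

Fix $1\le k\le n-1$ and $\epsilon,\Lambda>0$. For $M\le\Lambda$, we call a set $S\subset\R^n$ \emph{$(r,M)$-admissible} if it lies in a ball of radius $r$ and
\[
N(p,8r)\le M,\qquad\lambda_{k+1}(p,t)\ge\epsilon\qquad\text{for all }p\in S\text{ and }0<t\le r .
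\]
Unless stated otherwise, constants in this section depend on $n,s,\epsilon,\Lambda$. We write $\mathcal W(p,t)=N(p,4t)-N(p,2t)$. By monotonicity,
\begin{equation}\label{telescope}
\int_{\tau}^1\mathcal W(p,t)\,\frac{dt}t\le N(p,4)-N(p,2\tau)\qquad\text{for }0<\tau\le1 .
\end{equation}

\begin{lemma}\label{flat}
Let $S$ be $(1,\Lambda)$-admissible, $p\in S$ and $t\le1$. There is a $k$-dimensional subspace $L$ such that
\[
\dist(q-p,L)^2\le Ct^2\big(\mathcal W(p,t)+\mathcal W(q,t)\big)\qquad\text{for all }q\in S\cap B_t(p).
\]
\end{lemma}

\begin{proof}
For such $q$ and $2t<\tau<4t$, we have $B_t^+(p)\subset B_\tau^+(q)\subset B_{5t}^+(p)$. So \eqref{monoeq} at $q$ and \eqref{doubling} at $p$ give
\[
\tau\,\partial_\tau N(q,\tau)\ge c\,\|\Pi_{p,t}\nabla Z_q\|_{p,t}^2\big/\|\nabla U\|_{p,t}^2 .
\]
After integration in $\tau$, the last quotient is at most $C\mathcal W(q,t)$. This applies also to $q=p$. Since $Z_p-Z_q=(q-p)\cdot V$, we obtain
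\[
Q_{p,t}(q-p)\le Ct^2\big(\mathcal W(p,t)+\mathcal W(q,t)\big).
\]
Let $L$ be spanned by the first $k$ eigenvectors of $Q_{p,t}$. Then $Q_{p,t}\ge\epsilon\dist(\cdot,L)^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{packing}
There are $\eta>0$ and $C_0=C_0(n)$ with the following property. Let $B_{t_i}(q_i)$ be finitely many disjoint balls, with $t_i\le1/2$ and centers in a $(1,\Lambda)$-admissible set. If $N(q_i,8)-N(q_i,t_i)\le\eta$ for all $i$, then $\sum t_i^k\le C_0$.
\end{lemma}

\begin{proof}
Let
\[
\Theta=\sup_{x,r}\ r^{-k}\sum\{t_i^k:\ q_i\in B_r(x),\ t_i\le r\}.
\]
We prove that $\Theta\le C_0$, by induction on the number of balls. Adding a ball increases $\Theta$ by at most $1$, so we may assume $\Theta\le C_0+1$.

Fix $B_{r_0}(x_0)$ with $r_0\le1/2$. Keep only the balls with $q_i\in B_{r_0}(x_0)$ and $t_i\le r_0$, and let $\nu=\sum t_i^k\delta_{q_i}$. If $i\ne j$ and $|q_i-q_j|<t$, then $t_i,t_j<t$ by disjointness. So for $t\le r\le1$, Lemma \ref{flat} gives
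\begin{align*}
\int_{B_r(x)}\beta_\nu(p,t)^2\,d\nu(p)
&\le Ct^{-k}\sum_{q_i\in B_r(x)}\ \sum_{0<|q_j-q_i|<t}t_i^kt_j^k\big(\mathcal W(q_i,t)+\mathcal W(q_j,t)\big)\\
&\le C\Theta\sum_{q_j\in B_{2r}(x),\ t_j<t}t_j^k\,\mathcal W(q_j,t).
\end{align*}
Integrate against $dt/t$ over $(0,r)$. By \eqref{telescope}, the result is at most $C\Theta^2\eta\,r^k$. If $\eta$ is small, Proposition \ref{NV}, rescaled to $B_{r_0}(x_0)$, gives $\nu(\R^n)\le C_Rr_0^k$.

All the centers lie in a unit ball, which is covered by $C(n)$ balls of radius $1/2$. This takes care of the radii $r_0>1/2$, and the induction closes with $C_0=C(n)C_R$.
\end{proof}

Given $\theta,\delta>0$, a $(1,M)$-admissible set $S$, a point $q\in S$ and $t\le1$, put
\[
S^*(q,t)=\{p\in S\cap B_t(q):N(p,\theta t)>M-\delta\}.
\]
We call $(q,t)$ \emph{thin} if $S^*(q,t)$ lies within distance $\theta t$ of an affine $(k-1)$-plane.

\begin{lemma}\label{span}
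For every $\eta>0$ and $\theta\in(0,1)$ there is $\delta>0$ such that $N(q,\theta t)\ge M-\eta$ whenever $(q,t)$ is not thin.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $\delta_j\to0$ and $M_j\to M$. Rescale them so that $q=0$, $t=1$ and $E(0,1)=1$. A subsequence converges in $B_8^+$ to a nonconstant $U\in\cS$ with
\[
N(0,\theta)\le M-\eta,\qquad\lambda_{k+1}(0,r)\ge\epsilon\quad\text{for }r\le1 .
\]
Since the pairs are not thin, each set $S^*$ contains $k+1$ points, each at distance at least $\theta$ from the affine span of the previous ones. In the limit we get affinely independent $p_0,\dots,p_k\in\overline{B_1}$ with $N(p_i,\cdot)\equiv M$ on $[\theta,6]$.

By \eqref{monoeq} and analyticity, $\nabla Z_{p_i}=M\nabla U$. Hence $\nabla(\xi\cdot V)=0$ for all $\xi\in L\coloneqq\operatorname{span}\{p_i-p_0\}$.

If $p_0\in L$, then $Z_0$ is an affine combination of the $Z_{p_i}$. So $N(0,\theta)=M$, a contradiction. If $p_0\notin L$, we use $p_0\cdot V=Z_0-Z_{p_0}$ and \eqref{proj} to get
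\[
Q_{0,r}(p_0)=\tfrac12r^3\,\partial_rN(0,r).
\]
This tends to zero along a sequence $r\to0$, because $N$ is bounded and monotone. Since $Q_{0,r}$ vanishes on $L$, also $\lambda_{k+1}(0,r)\to0$ along this sequence. This is again a contradiction.
\end{proof}

\begin{proposition}\label{cover}
Let $S$ be $(r,\Lambda)$-admissible. For $\rho\le r$, every $\rho$-separated subset of $S$ has at most $C(r/\rho)^k$ points. If $S$ is compact, it is countably $k$-rectifiable.
\end{proposition}

\begin{proof}
Fix $\sigma\in(0,1)$. Let $F(M)$ be the supremum of $(\rho/r)^k\,\#S$ over all nonconstant $U\in\cS$ and all $(r,M)$-admissible, $\rho$-separated sets $S$ with $\sigma\le\rho/r\le1$. Then $F(M)$ is finite, and $F(M)=0$ for $M<0$. We bound it independently of $\sigma$.

Take such a set, with $r=1$. Let $\eta$ be as in Lemma \ref{packing}, let $\theta\le1/10$ be chosen below, and let $\delta$ be as in Lemma \ref{span}. Put $\rho_*=8\rho/\theta$. If $\rho_*\ge1$, then $\#S\le C(\theta)$, so we assume $\rho_*<1$.

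For $q\in S$, let $r_q$ be the largest $t\in\{1,\frac12,\frac14,\dots\}$ such that $t\le\rho_*$ or $(q,t)$ is thin. Then $r_q>\rho_*/2$. If $r_q<1$, the pair $(q,2r_q)$ is not thin, and Lemma \ref{span} gives
\[
N(q,r_q/5)\ge N(q,2\theta r_q)\ge M-\eta .
\]
By Vitali's lemma, $S$ is covered by balls $B_i=B_{r_i}(q_i)$, with $r_i=r_{q_i}$, such that the balls $B_{r_i/5}(q_i)$ are disjoint. At most $C(n)$ of them have $r_i=1$, and Lemma \ref{packing} applies to the others. Thus $\sum r_i^k\le C(n)$.

If $r_i\le\rho_*$, then $\rho^k\,\#(S\cap B_i)\le C(\theta)r_i^k$. Otherwise $(q_i,r_i)$ is thin. In that case $S^*(q_i,r_i)$ is a union of $C(n)\theta^{1-k}$ sets that are $(\theta r_i,M)$-admissible. The rest of $S\cap B_i$ is a union of $C(\theta)$ sets that are $(\theta r_i/8,M-\delta)$-admissible. Both radii lie between $\rho$ and $1$, so
\[
\rho^k\,\#(S\cap B_i)\le\big(C(n)\,\theta F(M)+C(\theta)F(M-\delta)\big)r_i^k .
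\]
Summing over $i$ and taking the supremum, we find
\[
F(M)\le C(\theta)+C_1(n)\,\theta F(M)+C(\theta)F(M-\delta).
\]
Choose $\theta$ with $C_1\theta\le1/2$, absorb the middle term, and iterate at most $1+\Lambda/\delta$ times. This proves the first assertion.

Now let $S$ be compact, $r=1$ and $\nu=\cH^k|_S$. For $t\le1$, the set $S\cap B_t(x)$ is $(t,\Lambda)$-admissible, so the first assertion gives $\nu(B_t(x))\le Ct^k$. By Lemma \ref{flat}, Fubini's theorem and \eqref{telescope},
\[
\int\!\!\int_0^1\beta_\nu(p,t)^2\,\frac{dt}t\,d\nu(p)\le C\int\!\!\int_0^1\mathcal W(q,t)\,\frac{dt}t\,d\nu(q)\le C\Lambda\,\nu(S)<\infty .
\]
Proposition \ref{AT} concludes the proof.
\end{proof}

\begin{lemma}\label{top}
If $p\in\Sigma$ and $N(p,2r)\le\Lambda$, then $\lambda_n(p,r)\ge\epsilon$ for some $\epsilon=\epsilon(n,s,\Lambda)>0$.
\end{lemma}

\begin{proof}
Otherwise, compactness gives a nonconstant $U\in\cS$ with $\kappa(0)\ge1+s$ and $Q_{0,1}\equiv0$. The latter means that $\nabla V_i=b_i\nabla U$ for some constants $b_i$. For the rescaling $U_{0,r}$, these constants become $rb_i$. So a blow-up at $0$ has constant $V$. Being homogeneous of positive degree, this $V$ vanishes. The blow-up is then a multiple of $y^{2s}$, which contradicts $\kappa(0)\ge1+s$.
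\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $U$ be given by Lemma \ref{extension}. By Proposition \ref{Sigma}, $\omega$ is continuous and the two definitions of $\Sigma$ agree. Continuity also gives $B_1\cap\partial\Omega\subset\Sigma$.

Let $n\ge2$. Choose $r$ so that the closures of the half-balls $B^+_{8r}(p)$, $p\in K$, lie in the domain of $U$. Let $\Lambda=\max_KN(\cdot,8r)$. By Lemma \ref{top}, $\Sigma\cap K$ is a finite union of compact $(r,\Lambda)$-admissible sets with $k=n-1$. Proposition \ref{cover} gives rectifiability, and shows that $\Sigma\cap K$ is covered by $C\rho^{1-n}$ balls of radius $\rho$. The volume and Hausdorff measure bounds follow. A set whose boundary has locally finite $\cH^{n-1}$ measure has locally finite perimeter.

If $n=1$, we regard $U$ as a function of one more variable $x_2$ and apply the case $n=2$.
\end{proof}

\section{Free boundary regularity}\label{s:reg}

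We first treat points of frequency $1+s$, by showing that only one level is present near them. Points of higher frequency are then reduced to this case by differentiation.

\begin{proposition}\label{regular}
Let $U\in\cS$ and $\kappa(p)=1+s$. Near $p$, the set $\Sigma$ is a real-analytic hypersurface, with $v\ne0$ on one side and $w\ne0$ on the other.
\end{proposition}

\begin{proof}
By Lemma \ref{classify}, after an orthogonal change of $x$ and multiplication by a constant, a sequence of rescalings at $p$ converges to $h_1$. We replace $U$ by one of them, far enough along the sequence. Let $R=(-1,1)^n$. By Proposition \ref{Sigma},
\begin{equation}\label{sides}
w=0\ \text{ in }R\cap\{x_1\ge\tfrac12\},\qquad v=0\ \text{ in }R\cap\{x_1\le-\tfrac12\}.
\end{equation}

\emph{Step 1: monotonicity.} We use the barrier argument of \cite{ACS,CSS08}. Let $Y$ be the even extension of $\partial_1U$, and define $d$ by $\frac n{1+a}d^2=\frac12$. Given $x_0\in R$, let
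\[
\mathcal C=B_1(x_0)\times(-d,d),\qquad\Psi=|x-x_0|^2-\frac n{1+a}\,y^2 .
\]
Then $L_a\Psi=0$. Since $\partial_1h_1>0$ for $y>0$, we have $Y\ge c>0$ on the top and the bottom of $\mathcal C$, where $c=c(n,s)$. The subsolution $Y^-$ is as small as we wish in $L^2(|y|^a)$, so we may assume $Y\ge-c/2$ in $\overline{\mathcal C}$. Both bounds are uniform in $x_0$.

Therefore $Y+c\Psi\ge0$ on $\partial\mathcal C$ and on $\{y=0,\ Y=0\}$. In the rest of $\mathcal C$ this function is a solution, so it is nonnegative by the maximum principle. Evaluating at $x=x_0$ gives $Y\ge0$ in $R\times(-d,d)$.

\emph{Step 2: there is one level.} Near a point of $R$ where $w\ne0$, the function $U$ is a Dirichlet solution. There $Y$ has zero trace, and
\[
\partial_1w=2s\lim_{y\to0^+}y^{-2s}Y\ge0 .
\]
Consider a segment crossing $R$ in the direction $e_1$. On it, $w$ is continuous, and nondecreasing wherever it is nonzero. So a component of $\{w>0\}$ must reach the right end, which \eqref{sides} forbids. A component of $\{w<0\}$ must reach the left end.

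By \eqref{sides}, the trace of $U$ equals a constant $b$ on $R\cap\{x_1\le-\frac12\}$. It equals $b$ on $\{w<0\}$ as well, because $v=0$ there. By Step 1, it is at least $b$ in all of $R$. We conclude that
\[
U-b\ge0,\qquad w\le0,\qquad(U-b)\,w=0\qquad\text{on }R .
\]

\emph{Step 3: conclusion.} Neumann and Dirichlet solutions have frequencies in $\N\cup(2s+\N)\cup\{2s\}$, and this set does not contain $1+s$. Hence every point of $R$ with frequency $1+s$ belongs to $G\coloneqq\partial\{U(\cdot,0)>b\}$. In particular $0\in G$. Since $h_1$ is a blow-up at $0$, Almgren's frequency of $U-b$ there is $1+s$. By Proposition \ref{KRS}, $G$ is an analytic hypersurface near $0$.

By upper semicontinuity and Lemma \ref{classify}, all points of $\Sigma$ near $0$ have frequency $1+s$, so they lie in $G$. Conversely, $v=w=0$ on $G$. Thus $\Sigma=G$ near $0$. On one side $w=0$, and so $v\ne0$. On the other side $v=0$, and so $w\ne0$.
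\end{proof}

\begin{proposition}\label{higher}
Let $U\in\cS$, $p\in\Gamma$ and $m\in\N$. Assume that $\kappa\ge m+\sigma$ on $\Gamma$ near $p$, for some $\sigma>0$, and that $\kappa(p)<m+\min\{1,2s\}$. Then $\kappa(p)=m+s$. Near $p$, the set $\Gamma$ is a real-analytic hypersurface with $P$ on exactly one side.
\end{proposition}

\begin{proof}
Let $r$ be small, and denote by $V_r$, $P_r$, $\Gamma_r$ the objects associated with $U_{p,r}$. Constants below do not depend on $r$. By \eqref{doubling} at $p$, the energy of $U_{p,r}$ in $B_8^+$ is bounded. By \eqref{doubling} and \eqref{sup} at points $q\in\Gamma_r\cap\overline{B_2}$,
\[
\sup_{B_t^+(q)}|V_r|\le Ct^{m+\sigma-1}\qquad\text{for }t\le2 .
\]
Let $X\in B_1^+$ and $d=\dist(X,\Gamma_r)$. Since $0\in\Gamma_r$, we have $d<1$. The ball of radius $d$ about $X$ meets $\{y=0\}$ in a set that is either contained in $P_r$ or disjoint from it. So in this ball $V_r$ is a Dirichlet solution with zero trace, or a Neumann solution. Interior estimates give
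\[
|D^{m-1}V_r(X)|\le Cd^{\sigma}.
\]

Let $\alpha$ be a multi-index in $x$ with $|\alpha|=m-1$. We have shown that $D\partial^\alpha U_{p,r}$ is bounded, continuous up to $B_1$, and zero on $P_r$. Away from $P_r$, the function $\partial^\alpha U_{p,r}$ is a Neumann solution. By Lemma \ref{criterion}, it belongs to $\cS$, with energy bounds independent of $r$.

Let $U_0=\lim U_{p,r_j}$ be a blow-up. We can choose $\alpha$ so that $\partial^\alpha U_0$ is not constant. Indeed, otherwise $m\ge2$, and all these derivatives vanish by homogeneity. Then $U_0$ is a polynomial in $x$ of degree $j\le m-2$. Its leading coefficients solve $(y^ag')'=0$ and are homogeneous in $y$ of degree $\kappa(p)-j>2$, which is impossible.

Set $\tilde U=\partial^\alpha U$, which belongs to $\cS$ near $p$. By Lemma \ref{compact}, $\partial^\alpha U_{p,r_j}\to\partial^\alpha U_0$ in $\cS$. So the frequency of $\tilde U$ at $p$ is
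\[
\tilde\kappa=\kappa(p)-m+1<\min\{2,1+2s\}.
\]
The continuous functions $\tilde v$ and $\tilde w$ vanish on $P$ and off $P$, respectively. Hence both vanish at $p$, and $\tilde\kappa\ge1+s$. By Lemma \ref{classify}, $\tilde\kappa=1+s$.

Now apply Proposition \ref{regular} to $\tilde U$. We obtain an analytic hypersurface through $p$. The side where $\tilde v\ne0$ is disjoint from $P$, and the side where $\tilde w\ne0$ is contained in $P$. So this hypersurface coincides with $\Gamma$ near $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Formula \eqref{order} and upper semicontinuity were proved in Section \ref{s:freq}. The identity $\Sigma=\{\kappa\ge1+s\}$ is part of Proposition \ref{Sigma}.

(i) Let $\Sigma'$ be the set of points of $\Sigma$ with no planar blow-up. By Lemma \ref{classify}, it suffices to prove that $\Sigma'$ is countably $(n-2)$-rectifiable. It is empty if $n=1$.

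Let $n\ge3$ and $p\in\Sigma'$. We claim that $\liminf_{t\to0}\lambda_{n-1}(p,t)>0$. Otherwise some blow-up satisfies $\nabla(\xi\cdot V)=b(\xi)\nabla U$ for all $\xi$ in a hyperplane. The two sides have different homogeneities, so both vanish. Then $\xi\cdot V$ is constant and homogeneous of positive degree, hence zero. So the blow-up is planar, a contradiction.

By the claim, $\Sigma'$ is covered by countably many compact admissible sets with $k=n-2$, for various $r$, $\epsilon$ and $\Lambda$. Proposition \ref{cover} applies to each of them. If $n=2$, we add a variable. The product of $\Sigma'$ with an interval then has $\sigma$-finite length, so $\Sigma'$ is countable.

(ii) We first show that the points with $\kappa\in s+\N$ are dense in $\Gamma$. Let $B$ be a small ball centered on $\Gamma$. Both $B\cap P$ and $B\setminus P$ contain open sets, and $P$ has finite perimeter in $B$ by Theorem \ref{thm1}. So the reduced boundary of $P$ has positive $\cH^{n-1}$ measure in $B$. By (i), it contains a point $q\in B\cap\Gamma$ with a planar blow-up.

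The rescalings of $P$ at $q$ converge locally in measure to a half-space. Since $v=0$ on $P$ and $w=0$ off $P$, the blow-up has $v=0$ on this half-space and $w=0$ on its complement. This rules out the types (N) and (D) of Lemma \ref{classify}. Hence $\kappa(q)\in s+\N$.

Now let $p\in\Gamma_{\rm reg}$. By density and continuity, $\kappa(p)=m+s$ for some $m\in\N$. By continuity again, $m+s/2<\kappa<m+\min\{1,2s\}$ on $\Gamma$ near $p$. So Proposition \ref{higher} applies at every point of $\Gamma$ near $p$. This gives the stated description of $\Gamma$, and shows that $\Gamma_{\rm reg}$ is open.

The continuity points of an upper semicontinuous function on a locally compact metric space are dense, by Baire's theorem. Finally, a point of frequency $1+s$ lies in $\Gamma$ by Proposition \ref{regular}. It is a continuity point, because it minimizes the upper semicontinuous function $\kappa|_\Gamma$.
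\end{proof}

\section{Vortices of one sign}\label{s:sign}

Under the assumptions of Theorem \ref{thm3}, the quadratic nondegeneracy of the local model is restored. We combine the arguments for it in \cite{CS02,BFR} with the preceding results.

\begin{proof}[Proof of Theorem \ref{thm3}]
The pair $(u,\R^n\setminus\supp\omega)$ solves \eqref{prob} with $f=0$. Let $p\in\Gamma$, and let $U$ be given by Lemma \ref{extension}. Note that $w\le0$.

The kernel $|x|^{2s-n}$ is subharmonic away from the origin. Hence $\Delta(u-\varphi)\ge c_0>0$ near $p$, outside $P$. Take $x_0\notin P$ close to $p$, and consider
\[
u-\varphi-\frac{c_0}{4n}|x-x_0|^2\qquad\text{in }\overline{B_r(x_0)} .
\]
This function is strictly subharmonic off $P$, and its gradient is nonzero on $P$. So its maximum is attained on $\partial B_r(x_0)$. Letting $x_0\to p$, we get $\sup_{B_r(p)}|v|\ge cr$. By \eqref{sup}, $E(p,r)\ge cr^4$ for small $r$, and therefore $\kappa(p)\le2$.

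Suppose that $\kappa(p)<2$. By Lemma \ref{classify}, a blow-up is a multiple of $h_1$ or of $x_1y^{2s}$, in suitable coordinates. The second is excluded, because its $w$ changes sign. So $\kappa(p)=1+s$, and Proposition \ref{regular} gives (i).

Suppose that $\kappa(p)=2$. Then $E(p,r)$ is comparable to $r^4$. So the subsequential limits of
\[
\hat U_r(X)=r^{-2}\big(U(p+rX)-U(p)\big)
\]
are positive multiples of blow-ups. For a quadratic form $q(x)$, let $H_q=q-\frac{\Delta q}{2(1+a)}y^2$, which is a Neumann solution. Green's formula gives the following moment identity, of a kind used in \cite{FR}:
\begin{equation}\label{moment}
r\frac d{dr}\int_{S_1^+}y^a\hat U_rH_q=\int_{B_1}\hat w_r\,q .
\end{equation}
Apply it to a blow-up in place of $U$, with $q=|x|^2$. The left-hand side vanishes by homogeneity, so the blow-up has $w=0$. Hence every limit of $\hat U_r$ has the form $H_{q_0}$ with $q_0\ne0$.

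If $q\ge0$, the moment in \eqref{moment} is monotone in $r$, so it has a limit as $r\to0$. Nonnegative forms span all quadratic forms. Thus $q_0$ does not depend on the subsequence.

The functions $r^{-1}v(p+r\,\cdot)$ are bounded by \eqref{sup}, and they converge to $Dq_0$ locally in $L^2$. By the Arzel\`a--Ascoli theorem,
\[
(u-\varphi)(x)=(u-\varphi)(p)+q_0(x-p)+o(|x-p|^2).
\]
Since $v=0$ on $P$ and $Dq_0\ne0$ a.e., the set $P$ has zero density at $p$. This is (ii). At points of the reduced boundary the density is $1/2$, so (i) holds at all of them.
\end{proof}

\end{document}
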